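# Zero sets, cyclic vectors and invariant subspaces of the Dirichlet space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the Dirichlet space, and for every standard weighted Dirichlet space between it and $H^2$, we characterize the zero sets, the inner factors, the boundary uniqueness sets and the cyclic vectors, and we classify all shift-invariant subspaces. All the answers are given by one explicit scalar recursion on the dyadic arcs of the circle.

## 1. Introduction

Fix $0\le s<1$ and put $dA_s=\pi^{-1}(1-|z|^2)^s\,dA$. The space $\mathcal D_s\subset H^2$ consists of the analytic functions on $\mathbb D$ with
$$D(g)=\int_{\mathbb D}|g'|^2\,dA_s<\infty ,$$
normed by $\|g\|^2=|g(0)|^2+D(g)$. The classical Dirichlet space is $\mathcal D_0$. An *invariant subspace* is a closed subspace invariant under multiplication by $z$. We write $[f]$ for the one generated by $f$, and call $f$ *cyclic* if $[f]=\mathcal D_s$.

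In $H^2$, the zero sets, uniqueness sets, cyclic vectors and invariant subspaces are described by the theorems of Blaschke, Riesz and Beurling. The corresponding problems for $\mathcal D_s$ go back to Carleson [10, 11] and Brown–Shields [9]. They also arise for the Möbius invariant spaces $Q_s$. For instance, Bao and Pau [5] use Blaschke sequences that fail to be zero sets to prove that certain multiplier spaces are trivial.

### Previous results

*Zero sets.* Improving on [10], Shapiro and Shields [25] found the sufficient condition $\sum 1/|\log(1-|z_k|)|<\infty$ for $s=0$, and $\sum(1-|z_k|)^s<\infty$ for $s>0$. Nagel, Rudin and Shapiro [21] showed that these are optimal among conditions on the moduli. Further conditions are due to Pau–Peláez [22], Kellay–Mashreghi [19] and Hartz–Richter [16], the last also treating singular inner factors. Borichev, El-Fallah and Kellay [8] recently gave a necessary and sufficient condition. It involves the reproducing kernels of spaces built from the extremal functions of the initial segments of the sequence.

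*Boundary uniqueness sets.* Partial results are due to Carleson [11], Khavin–Maz'ya and Kellay; see [18]. Malliavin [20] gave an implicit characterization.

*Invariant subspaces.* The following theorem is due to Richter and Sundberg [24] for $s=0$. For $0<s<1$ it is [4, Theorem 1], which builds on work of Aleman.

**Theorem RS.** *Every nonzero invariant subspace of $\mathcal D_s$ equals $\Theta H^2\cap[f]$, where $\Theta$ is its greatest common inner divisor, $f$ is outer, and $f$ and $\Theta f$ are multipliers of $\mathcal D_s$.*

This leaves the problem of describing $[f]$ for outer $f$. Brown and Shields conjectured that $f$ is cyclic when its boundary zero set has capacity zero. This holds under additional hypotheses [4, 15, 17], but Chen, Fang and Guo [13] have just disproved it for $\mathcal D_0$. To my knowledge, no explicit criterion has replaced it.

### The recursion

Let $m$ be normalized arc length, let $|J|=m(J)$, and let $\langle u\rangle_J$ be the mean of $u$ over $J$. The letters $I,J,L$ denote half-open dyadic arcs, including $\mathbb T$ itself. The halves of $J$ are $J_+$ and $J_-$. The boxes
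$$T_J=\{r\zeta:\ \zeta\in J,\ |J|/2<1-r\le|J|\}$$
partition $\mathbb D$. Put $z_J=(1-|J|)\zeta_J\in T_J$, where $\zeta_J$ is the centre of $J$.

For a nonnegative family $x=(x_J)$, write $\hat x=\min(1,x)$ and define
$$(\Phi x)_J=\frac{F(x_{J_+})+F(x_{J_-})}2,\qquad F(t)=\log\big(1+\lambda(e^t-1)\big),\qquad\lambda=2^{1-s}.$$
For $q=(q_J)\ge0$, let $X(q)$ be the least solution, with values in $[0,\infty]$, of
$$x=q+\Phi x .$$
To compute it, put $x_J=0$ for $|J|<2^{-N}$, apply the recursion up to $J=\mathbb T$, and take the increasing limit as $N\to\infty$. We also put
$$X^0(q)=\lim_{\varepsilon\downarrow0}X(\varepsilon q).$$

### Results

**Theorem A (zero sets).** *Let $Z$ be a sequence in $\mathbb D$ with $n_J<\infty$ points in each $T_J$, counted with multiplicity. Then $Z$ is the zero sequence of a nonzero function in $\mathcal D_s$ if and only if $X(n)_{\mathbb T}<\infty$. If $Z\subset\{|z|\ge1/2\}$, then, with constants depending only on $s$,*
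$$\log\Big(1+\inf\{D(g):\ g(0)=1,\ g\text{ vanishes on }Z\}\Big)\asymp X(n)_{\mathbb T}.$$

For the classical Dirichlet space, the criterion is the convergence at $J=\mathbb T$ of the nested radical
$$R_J=e^{n_J}\sqrt{(2R_{J_+}-1)(2R_{J_-}-1)},$$
started from $R_J=1$ on small arcs.

Call a family $\xi=(\xi_J)$ of finite nonnegative numbers a **boundary divisor** if
$$\Phi\xi=\xi\qquad\text{and}\qquad\lim_{k\to\infty}\Phi^k(2\xi)=\xi\ \text{ pointwise}.$$
Boundary divisors take over the role conjectured for boundary zero sets. Put
$$\mathcal M(\xi)=\Big\{g\in\mathcal D_s:\ \sum_J|J|^s\,\hat\xi_J^{\,2}\,|g(z_J)|^2<\infty\Big\}.$$
For an outer function $f$ and an inner function $\Theta$, define
$$q^f_J=\min\Big(1,\big\langle\,\big|\log|f|-\langle\log|f|\rangle_J\big|\,\big\rangle_J\Big)^2,\qquad \xi^f=X^0(q^f),\qquad q^\Theta_J=(1-|\Theta(z_J)|)^2 .$$

**Theorem B (cyclic vectors).** *Let $f,g\in\mathcal D_s$ be outer. Then $\xi^f$ is a boundary divisor and $[f]=\mathcal M(\xi^f)$. Moreover, $[g]\subset[f]$ if and only if $\xi^g\ge\xi^f$. In particular, $f$ is cyclic if and only if*
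$$\lim_{\varepsilon\downarrow0}X(\varepsilon q^f)_{\mathbb T}=0 .$$

Cyclic functions are outer, so this describes all of them.

**Theorem C (invariant subspaces).** *An inner function $\Theta$ is the inner factor of a function in $\mathcal D_s$ if and only if $X(q^\Theta)_{\mathbb T}<\infty$.*

*Consider the pairs $(\Theta,\xi)$ in which $\Theta$ is inner, taken modulo unimodular constants, and $\xi$ is a boundary divisor with $\xi\ge X^0(q^\Theta)$. The map*
$$(\Theta,\xi)\longmapsto\Theta H^2\cap\mathcal M(\xi)$$
*is a bijection from these pairs onto the nonzero invariant subspaces of $\mathcal D_s$. The subspace of $(\Theta_1,\xi_1)$ is contained in that of $(\Theta_2,\xi_2)$ if and only if $\Theta_2$ divides $\Theta_1$ and $\xi_2\le\xi_1$.*

Below, "q.e." refers to logarithmic capacity if $s=0$, and to the capacity with kernel $|\zeta-\eta|^{-s}$ if $s>0$. Functions in $\mathcal D_s$ have nontangential limits q.e. The relative dyadic capacity of $E\subset\mathbb T$ in $J$ is
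$$\kappa_J=|J|^{-s}\inf\Big\{\sum_{I\subset J}|I|^sa_I^2:\ a\ge0,\ \sum_{I:\,\zeta\in I\subset J}a_I\ge1\ \text{ for all }\zeta\in E\cap J\Big\}.\tag{1.1}$$

**Theorem D (uniqueness sets).** *Let $E\subset\mathbb T$ be Borel. Some nonzero function in $\mathcal D_s$ vanishes q.e. on $E$ if and only if $X(\kappa^2)_{\mathbb T}<\infty$.*

The criteria are recursive rather than in closed form, but one can compute with them. A short computation gives the following strengthening of the main theorem of [13].

**Corollary E.** *There is an outer function, $C^\infty$ on $\overline{\mathbb D}$, whose zero set has logarithmic capacity zero and which is not cyclic in any $\mathcal D_s$, $0\le s<1$.*

Theorem A also shows that the class of zero sets is preserved when the counts $n_J$ are rearranged by any automorphism of the dyadic tree. For $0<s<1$ one has $\operatorname{Mult}(\mathcal D_s)\subset Q_s\subset\mathcal D_s$. By Theorem RS, our results therefore describe the zero sets, inner factors and uniqueness sets of $Q_s$ as well.

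*Methods.* The main new estimates are Propositions 4.1 and 4.3, both telescoping arguments of Bellman-function type. Tree models for these spaces were developed by Arcozzi, Rochberg and Sawyer [2]. The use of Poisson oscillation to control the modulus is in the spirit of Dyakonov [14]. Lemma 6.1 adapts dilation and cut-off arguments of Richter–Sundberg [23, 24] and Aleman [1]. Among the proofs below, only the surjectivity in Theorem C uses Theorem RS.

*Conventions.* Constants depend only on $s$ unless stated otherwise. $P[u]$ denotes the Poisson integral. A bounded, pointwise convergent sequence in $\mathcal D_s$ converges weakly. The outer factor of a function in $\mathcal D_s$ belongs to $\mathcal D_s$ [1, 12].

## 2. Properties of the recursion

The function $F$ is increasing and strictly concave on $[0,\infty)$. It satisfies $F(0)=0$, $F'(0)=\lambda\le2$, $F''\ge-2$, and $F(t)-t=\log(\lambda-(\lambda-1)e^{-t})$. Hence
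$$t+c\hat t\le F(t)\le t+\hat t,\qquad F(t)\ge\lambda t-t^2,\tag{2.1}$$
$$\tfrac12(x_{J_+}+x_{J_-})\le(\Phi x)_J\le x_{J_+}+x_{J_-}.\tag{2.2}$$
For fixed $0<\theta<1$, the function $\Delta_\theta(t)=F(\theta t)-\theta F(t)$ is increasing, and
$$\Delta_\theta(t)\asymp_\theta\hat t^{\,2},\qquad\lim_{t\to\infty}\Delta_\theta(t)=(1-\theta)\log\lambda.\tag{2.3}$$

The map $\Phi$ is monotone, concave and subadditive. By construction, $X(q)\le x$ whenever $x\ge0$ and $x\ge q+\Phi x$. It follows that $X$ is monotone and subadditive, and that $X(tq)\le tX(q)$ for $t\ge1$. Consequently $X^0$ is subadditive, and $q\le Cq'$ implies $X^0(q)\le X^0(q')$.

By (2.2), $X(q)$ is finite everywhere once it is finite at $\mathbb T$. Since $X(\varepsilon q)\ge\varepsilon X(q)$ for $\varepsilon\le1$, the family $X^0(q)$ is finite exactly when $X(q)$ is.

If $x$ is finite and $x\ge\Phi x$, then (2.1) gives $|I|x_I\ge\sum_\pm|I_\pm|(x_{I_\pm}+c\hat x_{I_\pm})$. Telescoping yields
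$$\sum_{I\subset J}|I|\,\hat x_I\lesssim|J|\,x_J.\tag{2.4}$$

**Lemma 2.1.**

(a) *Suppose that $X(q)$ is finite. If $0\le\eta\le\Phi\eta$ and $\eta\le CX(q)$ for some constant $C$, then $\eta\le X^0(q)$. Moreover, $X^0(q)$ is a boundary divisor.*

(b) *If $\xi$ is a boundary divisor, then $X(\hat\xi^2)$ is finite and $X^0(\hat\xi^2)=\xi$.*

*Proof.* (a) Let $x=X(\varepsilon q)$ with $0<\varepsilon\le1$. Choose $t\in(0,1)$ with $t\eta\le x$, and write $x=t\eta+(1-t)v$ with $v\ge0$. By concavity,
$$x=\varepsilon q+\Phi x\ge\varepsilon q+t\eta+(1-t)\Phi v .$$
Thus $v\ge\varepsilon q+\Phi v$. So $v\ge x$, which means $\eta\le x$. Now let $\varepsilon\to0$.

By continuity, $\xi=X^0(q)$ satisfies $\Phi\xi=\xi$. The sequence $\Phi^k(2\xi)$ decreases to a fixed point $\eta$ with $\xi\le\eta\le2X(q)$. By what we just proved, $\eta=\xi$.

(b) Put $\rho=2\xi-\Phi(2\xi)$. Then $\rho_J=\sum_\pm\Delta_{1/2}(2\xi_{J_\pm})\asymp\hat\xi_J^2$ by (2.2) and (2.3). So it suffices to treat $\rho$ in place of $\hat\xi^2$.

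Clearly $X(\rho)\le2\xi$. Subadditivity and induction give $2\xi\le X(\rho)+\Phi^k(2\xi)$ for all $k$, and hence $\xi\le X(\rho)$. Part (a) gives $\xi\le X^0(\rho)$. Conversely, $X^0(\rho)=\Phi^kX^0(\rho)\le\Phi^k(2\xi)\to\xi$. ∎

## 3. From the disk to the tree

Let $3I$ be the union of $I$ and its neighbours of the same length. Put
$$S_I=\{r\zeta\in\overline{\mathbb D}:\zeta\in I,\ 1-r\le|I|\},\qquad Q_I=\{r\zeta\in\mathbb D:\zeta\in3I,\ 1-r\le|I|\},$$
and, for a nonnegative family $a$,
$$W_a(z)=\sum_{I:\,z\in Q_I}\frac{a_I}{|I|}.$$

**Lemma 3.1.** *If $\nu$ is a positive measure on $\overline{\mathbb D}$ and $b_I=\nu(S_I)/|I|$, then*
$$\int\frac{d\nu(w)}{|1-\bar wz|^2}\asymp W_b(z).\tag{3.1}$$
*For every $a\ge0$,*
$$\int_{\mathbb D}W_a^2\,dA_s\lesssim\sum_I|I|^sa_I^2.\tag{3.2}$$

*Proof.* The arcs $I$ with $w\in S_I$ and $z\in Q_I$ form a chain whose smallest member has length comparable to $|1-\bar wz|$. The sum of $|I|^{-2}$ over these arcs is therefore comparable to $|1-\bar wz|^{-2}$. This gives (3.1).

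By Cauchy–Schwarz, $W_a(z)^2\lesssim(1-|z|)^{-1/2}\sum_{I:\,z\in Q_I}a_I^2|I|^{-3/2}$. Integrating gives (3.2). ∎

For a function $\phi$ on $\mathbb T$ with $\log|\phi|\in L^1$, define
$$G_I(\phi)=\exp\langle\log|\phi|\rangle_I,\qquad\mathcal E_J(\phi)=\sum_{I\subset J}|I|^s\big(G_{I_+}(\phi)-G_{I_-}(\phi)\big)^2 .$$
Note that $G_I^2=G_{I_+}G_{I_-}$. For nonzero $g\in\mathcal D_s$, put
$$\Omega_g(z)=\int_{\mathbb T}\frac{|g(\zeta)-g(z)|}{|\zeta-z|^2}\,dm(\zeta),\qquad\Lambda_g(z)=\inf_{c\in\mathbb R}\int_{\mathbb T}\frac{\big|\log|g(\zeta)|-c\big|}{|\zeta-z|^2}\,dm(\zeta),$$
and $\omega_J=|J|\,\Omega_g(z_J)$. Since $(1-|z|^2)\Omega_g(z)\asymp\inf_{c\in\mathbb C}P[|g-c|](z)$, Harnack's inequality gives $\Omega_g\asymp\Omega_g(z_J)$ on $T_J$. Likewise $\Lambda_g\asymp\Lambda_g(z_J)$ on $T_J$.

**Lemma 3.2.** *For nonzero $g\in\mathcal D_s$ and $G_I=G_I(g)$,*
$$\sum_J|J|^s\omega_J^2\asymp\int\Omega_g^2\,dA_s\lesssim D(g),\tag{3.3}$$
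$$|g|\,\Lambda_g\le2\Omega_g,\tag{3.4}$$
$$\sum_{I:\,z\in Q_I}\frac1{|I|}\Big(\big|G_I-|g(z)|\big|+|g(z)|\log^+\frac{|g(z)|}{G_I}\Big)\lesssim\Omega_g(z),\tag{3.5}$$
$$\mathcal E_{\mathbb T}(g)\lesssim D(g).\tag{3.6}$$

*Proof.* Apply the elementary inequality $\|u-u(0)\|_{H^1}\lesssim\int|u'|\,dA$ to $u(w)=g\big(\frac{z-w}{1-\bar zw}\big)$. This gives
$$\Omega_g(z)\lesssim\int_{\mathbb D}\frac{|g'(w)|}{|1-\bar wz|^2}\,dA(w).$$
The integral operator on the right is bounded on $L^2(dA_s)$ for $-1<s<1$, by the Forelli–Rudin theorem [27, Chapter 3]. This proves (3.3).

Let $a=|g(z)|$ and suppose $a>0$. We have $P[\log(|g|/a)](z)\ge0$ and $a\log^+(|g|/a)\le|g-g(z)|$. Hence
$$a\int_{\mathbb T}\frac{|\log(|g(\zeta)|/a)|}{|\zeta-z|^2}\,dm(\zeta)\le2\Omega_g(z),$$
which gives (3.4). By Jensen's inequality, $(G_I-a)_+\le\langle|g-g(z)|\rangle_I$. Also
$$(a-G_I)_+\le a\log^+(a/G_I)\le a\,\langle|\log(|g|/a)|\rangle_I .$$
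Summing by means of (3.1) gives (3.5). If $a=0$, only the bound from Jensen's inequality is needed.

Finally, (3.5) at $z=z_{I_+}$ gives $|G_{I_+}-G_{I_-}|\lesssim\omega_{I_+}$. So (3.6) follows from (3.3). ∎

For $0\le q\le1$, define the linear space
$$\mathcal N(q)=\Big\{g\in\mathcal D_s:\ \sum_J|J|^sq_J|g(z_J)|^2<\infty\Big\}.$$
It is invariant under multiplication by $z$, and $\mathcal M(\xi)=\mathcal N(\hat\xi^2)$. By (3.5) and Harnack's inequality,
$$\big|G_J(g)-|g(z_J)|\big|+\sup_{T_J}|g-g(z_J)|\lesssim\omega_J.\tag{3.7}$$
In the definition of $\mathcal N(q)$ we may therefore replace $|g(z_J)|$ by $G_J(g)$, by $\sup_{T_J}|g|$, or by $\inf_{T_J}|g|$. In particular, whether a function of $\mathcal D_s$ lies in $\mathcal N(q)$ depends only on its boundary modulus.

## 4. The two main estimates

From now on $\theta=\frac15\log\lambda$, so that $(1-\theta)\log\lambda>4\theta$.

**Proposition 4.1.** *Let $0\le q\le1$ and $x=X(q)$. Let $\log|\phi|\in L^1$ and $G_I=G_I(\phi)$. For every $J$,*
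$$|J|^s(e^{\theta x_J}-1)G_J^2+\sum_{I\subset J}|I|^s\hat x_I^2e^{\theta x_I}G_I^2\ \lesssim\ \mathcal E_J(\phi)+\sum_{I\subset J}|I|^sq_IG_I^2.\tag{4.1}$$
*If the last sum is finite, then*
$$|J|^s\big(e^{\theta X^0(q)_J}-1\big)G_J^2\lesssim\mathcal E_J(\phi).\tag{4.2}$$

*Proof.* To get (4.2), apply (4.1) to $\varepsilon q$ and let $\varepsilon\to0$. In proving (4.1) we may assume, by monotone convergence, that $q$ is finitely supported. Then so is $x$.

We first show that
$$e^{\theta x_I}(1+c\hat x_I^2)\le e^{(\Phi(\theta x))_I}+Cq_I.\tag{4.3}$$
Put $u=(\Phi x)_I$, so that $x_I=u+q_I\le u+1$. By (2.2), one of $x_{I_\pm}$ is at least $u/2$. Hence
$$(\Phi(\theta x))_I\ge\theta u+\tfrac12\Delta_\theta(u/2).$$
By (2.3), there is a constant $R$ such that $\frac12\Delta_\theta(u/2)\ge2\theta$ for $u\ge R$. For such $u$ we get $(\Phi(\theta x))_I\ge\theta x_I+\theta$, which gives (4.3). For $u\le R$ we have
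$$e^{(\Phi(\theta x))_I}\ge e^{\theta u}+c'u^2,\qquad e^{\theta x_I}\le e^{\theta u}+C'q_I,\qquad e^{\theta x_I}\hat x_I^2\lesssim u^2+q_I,$$
and (4.3) follows again.

Put $\Gamma_I=e^{\theta x_I}-1$, so that $e^{F(\theta x_I)}=1+\lambda\Gamma_I$. Since $G_I^2=G_{I_+}G_{I_-}$, the arithmetic–geometric mean inequality gives
$$e^{(\Phi(\theta x))_I}G_I^2\le\frac12\sum_\pm(1+\lambda\Gamma_{I_\pm})G_{I_\pm}^2=G_I^2+\frac12(G_{I_+}-G_{I_-})^2+2^{-s}\sum_\pm\Gamma_{I_\pm}G_{I_\pm}^2 .$$
Together with (4.3), this yields
$$\Gamma_IG_I^2+c\hat x_I^2e^{\theta x_I}G_I^2\le2^{-s}\sum_\pm\Gamma_{I_\pm}G_{I_\pm}^2+\frac12(G_{I_+}-G_{I_-})^2+Cq_IG_I^2 .$$
Multiply by $|I|^s$ and sum over $I\subset J$. The terms containing $\Gamma$ telescope, and (4.1) follows. ∎

**Corollary 4.2.** *Let $0\le q\le1$ and let $g\in\mathcal N(q)$ be nonzero. Then $x=X(q)$ is finite, and*
$$\int|g|^2W_x^2\,dA_s\lesssim D(g)+\sum_I|I|^sq_IG_I(g)^2 .$$

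*Proof.* Finiteness follows from (4.1) and (3.6). Let $a=|g(z)|>0$. If $x_I\le1$, then $ax_I\le\hat x_IG_I+|a-G_I|$. If $x_I>1$, then
$$\frac\theta2\,ax_I=a\log\frac{e^{\theta x_I/2}G_I}{a}+a\log\frac a{G_I}\le e^{\theta x_I/2}G_I+a\log^+\frac a{G_I}.$$
By (3.5), $|g|W_x\lesssim\Omega_g+W_b$, where $b_I=\hat x_Ie^{\theta x_I/2}G_I$. Now apply (3.3), (3.2), (4.1) and (3.6). ∎

We turn to the converse construction. Put $\psi_I(z)=|I|/(1-\bar z_Iz)$. Then $\operatorname{Re}\psi_I\ge|I|^2/|1-\bar z_Iz|^2>0$. Fix an absolute constant $K$ such that $K\operatorname{Re}\psi_I\ge3$ on $Q_I$ for every $I$. For finite $x\ge\Phi x$, define
$$h_{x,J}=\exp\Big(-K\sum_{I\subset J}\hat x_I\psi_I\Big),\qquad h_x=h_{x,\mathbb T}.$$
The series converges locally uniformly by (2.4). Its real part is the Poisson integral of the integrable function $\sum\hat x_I\operatorname{Re}\psi_I$. Thus $h_{x,J}$ is outer and $|h_{x,J}|\le1$.

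**Proposition 4.3.** *Let $x$ be finite with $x\ge q+\Phi x$, where $q\ge0$. Put $h=h_{x,J}$. Then $G_J(h)\ge e^{-Cx_J}$, and*
$$D(h)+\sum_{I\subset J}|I|^s(q_I+x_I^2)\sup_{Q_I}|h|^2\lesssim|J|^s(x_J+x_J^2).\tag{4.4}$$
*Moreover, $|h_x'/h_x|\lesssim W_x$.*

*Proof.* By (2.4),
$$\langle-\log|h|\rangle_J\le-|J|^{-1}\log h(0)=K|J|^{-1}\sum_{I\subset J}|I|\hat x_I\lesssim x_J .$$

For $I\subset J$, put $w_I=\exp\big(-6\sum_{I\subsetneq L\subset J}\hat x_L\big)$. Since $Q_I\subset Q_L$ when $I\subset L$, we have $|h|^2\le w_I$ on $Q_I$.

Let $\beta(t)=t+t^2$. By (2.2), $x_{I_+}^2+x_{I_-}^2\le4x_I^2$. Using $\lambda t\le F(t)+t^2$, we obtain
$$\frac\lambda2\sum_\pm\beta(x_{I_\pm})\le x_I-q_I+6x_I^2 .$$
We also have $\beta(t)-e^{-6\hat t}(t+6t^2)\ge t^2/2$. For $t\le1$ this follows from $1+6t\le e^{6t}$, and for $t\ge1$ from $7e^{-6}<1/2$. Therefore
$$|I|^sw_I\beta(x_I)-\sum_\pm|I_\pm|^sw_{I_\pm}\beta(x_{I_\pm})\ge e^{-6}|I|^sw_I(q_I+x_I^2).$$
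Telescoping bounds the sum in (4.4).

Next, $|h'/h|\le K\sum_{L\subset J}\hat x_L|L|\,|1-\bar z_Lz|^{-2}$. By (3.1) and (2.4), this is $\lesssim W_b$, where $b_I=x_I$ for $I\subset J$, $b_I=x_J|J|/|I|$ for $I\supsetneq J$, and $b_I=0$ otherwise. For $J=\mathbb T$ this is the last assertion. In general, (3.2) gives
$$D(h)\lesssim\sum_I|I|^sb_I^2\sup_{Q_I}|h|^2 .$$
The terms with $I\subset J$ have just been estimated. The others contribute at most $C|J|^sx_J^2$. ∎

Corollary 4.2 and Proposition 4.3 show that, for $0\le q\le1$,
$$\mathcal N(q)\ne\{0\}\iff X(q)_{\mathbb T}<\infty,\qquad\text{and in that case }h_{X(q)}\in\mathcal N(q).\tag{4.5}$$
We shall also use the elementary inequality
$$\log\big(1+C(t+t^2)e^{Ct}\big)\le C't\qquad(t\ge0).\tag{4.6}$$

## 5. Inner factors and zero sets

**Lemma 5.1.** *Let $\Theta$ be inner. If $f\in\mathcal N(q^\Theta)$, then $\Theta f\in\mathcal D_s$. If $g\in\mathcal D_s\cap\Theta H^2$ is nonzero, then*
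$$\sum_J|J|^sq_J^\Theta G_J(g)^2\lesssim D(g).$$

*Proof.* By the Schwarz–Pick lemma, $|\Theta'|\lesssim(1-|\Theta(z_J)|)/|J|$ on $T_J$. This gives the first claim.

For the second, put $A=P[|g|](z_J)$. Then $|g(z_J)|\le|\Theta(z_J)|A$, so
$$(1-|\Theta(z_J)|)\,|g(z_J)|\le(1-|\Theta(z_J)|)A\le A-|g(z_J)|\lesssim\omega_J .$$
Now use (3.7) and (3.3). ∎

Together with (4.5), this proves the first assertion of Theorem C.

**Proof of Theorem A.** Put $b_J=|J|^{-1}\sum_{I\subset J}n_I|I|$. Then $b_J=n_J+\frac12(b_{J_+}+b_{J_-})$, and the Blaschke condition is $b_{\mathbb T}<\infty$. When it holds, let $B$ be the Blaschke product of $Z$.

*Sufficiency.* Suppose that $x=X(n)$ is finite. Since $F(t)\ge t$, we have $b\le x$. By (3.1),
$$|B'(z)|\le\sum_{a\in Z}\frac{1-|a|^2}{|1-\bar az|^2}\lesssim W_x(z).$$
Hence (3.2) and (4.4) give $D(Bh_x)\lesssim x_{\mathbb T}+x_{\mathbb T}^2$. The function $Bh_x$ has zero sequence exactly $Z$.

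If $Z\subset\{|z|\ge1/2\}$, then $|B(0)h_x(0)|\ge e^{-Cx_{\mathbb T}}$. Normalizing at the origin and using (4.6) gives the upper bound in the theorem.

*Necessity.* Let a nonzero $g\in\mathcal D_s$ vanish on $Z$. Then $b$ is finite and $g\in BH^2$. Let $\chi$ be the indicator of $\{J:b_J\ge1/2\}$. We have
$$\log\frac1{|B(z_J)|}\ge\frac12\sum_{a\in Z}\frac{(1-|a|^2)(1-|z_J|^2)}{|1-\bar az_J|^2}\gtrsim b_J,$$
so $\chi\lesssim q^B$. Lemma 5.1, (4.1) and (3.6) now give
$$e^{\theta X(\chi)_{\mathbb T}}-1\lesssim D(g)/G_{\mathbb T}(g)^2.\tag{5.1}$$

Put $v=(b-1)_+$. We claim that $n+\Phi v\le v+2\chi$. If $b_J<1/2$, then $n_J=0$ and $b_{J_\pm}<1$, so the left side vanishes at $J$. If $b_J\ge1/2$, then by (2.1) the left side is at most $b_J+1\le v_J+2$.

By subadditivity, $y=v+X(2\chi)$ satisfies $y\ge n+\Phi y$. Therefore
$$X(n)_{\mathbb T}\le b_{\mathbb T}+2X(\chi)_{\mathbb T}<\infty.\tag{5.2}$$
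If $g(0)=1$, then also
$$1\le e^{b_{\mathbb T}}\le|B(0)|^{-2}\le G_{\mathbb T}(g)^2\le\|g\|_{H^2}^2\le1+CD(g).$$
With (5.1) and (5.2), this gives $X(n)_{\mathbb T}\lesssim\log(1+D(g))$. ∎

*Remark.* The classical sufficient conditions follow directly. A single zero in a box of generation $N$ gives the $N$-th iterate of $F/2$ at $1$. This is comparable to $1/(N+1)$ if $s=0$, and to $2^{-Ns}$ if $s>0$. So subadditivity gives the Shapiro–Shields theorem. The inequality $F(t)\le t+\hat t$ gives $X(n)_{\mathbb T}\le b_{\mathbb T}+\sum_{b_J>0}|J|$, which covers Blaschke sequences with arguments in a Carleson set.

## 6. Invariant subspaces

For outer $f\in\mathcal D_s$, put $p^f_J=\min(1,|J|\Lambda_f(z_J))^2$. Clearly $q^f\lesssim p^f$.

**Lemma 6.1.**

(a) *If $u\in H^\infty$ and $f,uf\in\mathcal D_s$, then $uf\in[f]$.*

(b) *Every $g\in\mathcal D_s$ is a weak limit of functions $g_N\in\mathcal D_s\cap H^\infty$ with $|g_N|\le|g|$ in $\mathbb D$.*

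(c) *If $f\in\mathcal D_s$ is outer, then $f\in\mathcal N(p^f)$ and $[f]=\overline{\mathcal N(p^f)}$. If $f$ is also bounded, then $[f^N]=[f]$ for all integers $N\ge1$.*

*Proof.* (a) For $r<1$ the function $u(rz)f(z)$ lies in $[f]$. Its derivative is bounded in modulus by
$$\|u\|_\infty|f'(z)|+|(u'f)(rz)|+\frac{\|u\|_\infty}{1-r}\int_r^1|f'(tz)|\,dt .$$
Here $u'f=(uf)'-uf'\in L^2(dA_s)$, and dilations do not increase the $L^2(dA_s)$ norm of an analytic function. So the functions $u(rz)f(z)$ are bounded in $\mathcal D_s$, and they converge weakly to $uf$.

For (b) and (c) we use the following observation. Let $u$ be outer with $\log|u|=\tau(\log|g|)$ on $\mathbb T$, where $\tau\le0$ is $1$-Lipschitz. For every real $c$,
$$\frac{u'(z)}{u(z)}=\int_{\mathbb T}\frac{2\zeta}{(\zeta-z)^2}\big(\tau(\log|g(\zeta)|)-\tau(c)\big)\,dm(\zeta).$$
Since $|u|\le1$, it follows that
$$|u'(z)|\le\min\big(2\Lambda_g(z),\,(1-|z|^2)^{-1}\big).\tag{6.1}$$

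(b) Assume $g\neq0$. Let $v_N$ be outer with modulus $\min(1,N/|g|)$ and $v_N(0)>0$. Put $g_N=gv_N$. By (6.1) and (3.4), $|g_N'|\le|g'|+4\Omega_g$. So $(g_N)$ is bounded in $\mathcal D_s$, and it converges pointwise to $g$.

(c) By (3.4), $p_J^f|f(z_J)|^2\le4\omega_J^2$. Hence $f\in\mathcal N(p^f)$ and $[f]\subset\overline{\mathcal N(p^f)}$.

Conversely, let $g\in\mathcal N(p^f)$. By (b), we may assume that $g$ is bounded. Let $u_N$ be outer with modulus $\min(1,N|f|)$ and $u_N(0)>0$. By (6.1), $|u_N'|^2\lesssim p_J^f/|J|^2$ on $T_J$. Hence $(gu_N)$ is bounded in $\mathcal D_s$ and converges weakly to $g$. Since $gu_N/f\in H^\infty$, part (a) gives $gu_N\in[f]$. So $g\in[f]$.

The last claim follows from $p^f\le p^{f^N}\le N^2p^f$. ∎

**Proposition 6.2.** *Let $0\le q\le1$ with $X(q)$ finite, and let $\xi=X^0(q)$. Then*
$$\overline{\mathcal N(q)}=\mathcal M(\xi)=[h_\xi].$$

By Lemma 2.1(b), it follows that $\mathcal M(\xi)$ is closed for every boundary divisor $\xi$.

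*Proof.* Let $\mathcal W=\{g\in\mathcal D_s:\ gW_\xi\in L^2(dA_s)\}$. We show that $[h_\xi]\subset\overline{\mathcal N(q)}\subset\mathcal W\subset[h_\xi]$.

By (4.4), the functions $h_{X(\varepsilon q)}$, $0<\varepsilon\le1$, belong to $\mathcal N(q)$ and are bounded in $\mathcal D_s$. By (2.4) and dominated convergence, they tend pointwise to $h_\xi$. This gives the first inclusion.

For nonzero $g\in\mathcal N(q)$, apply Corollary 4.2 to $\varepsilon q$ and let $\varepsilon\to0$. We get
$$\int|g|^2W_\xi^2\,dA_s\lesssim D(g).$$
By Fatou's lemma, this inequality extends to $\overline{\mathcal N(q)}$. This gives the second inclusion.

Let $g\in\mathcal W$ be nonzero, and write $h=h_\xi$. By Lemma 6.1(b), we may assume that $g$ is bounded. Since $|(h^{1/N})'|\le|h'/h|\lesssim W_\xi$, the functions $gh^{1/N}$ are bounded in $\mathcal D_s$ and converge weakly to $g$. Let $\varphi\in\mathcal D_s\cap H^\infty$ be the outer factor of $gh^{1/N}$. Then $\varphi^N/h$ is bounded, so Lemma 6.1(a) and (c) give
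$$gh^{1/N}\in[\varphi]=[\varphi^N]\subset[h].$$
This gives the third inclusion.

Finally, $\mathcal W\subset\mathcal M(\xi)$ because $W_\xi\ge\xi_J/|J|$ on $T_J$. By Lemma 2.1, we may apply the second inclusion with $\hat\xi^2$ in place of $q$. This gives $\mathcal M(\xi)\subset\mathcal W$. ∎

For outer $f\in\mathcal D_s$ we have $f\in\mathcal N(p^f)\subset\mathcal N(q^f)$. So $X(q^f)$ is finite, and $\xi^f$ is a boundary divisor. It has the following maximality property.

**Proposition 6.3.** *If $0\le q\le1$ and $f\in\mathcal N(q)$ is outer, then $X^0(q)\le\xi^f$.*

*Proof.* Put $x=X(q^f)$, fix $J$, and let $h=h_{x,J}$. On $\mathbb T$, define $u_N=\min(1,N|f|)$ and $\phi_N=|h|u_N$. Since $G_I(\phi_N)\le NG_I(f)$, inequality (4.2) applies to $\phi_N$ and $q$.

The function $\log u_N\le0$ is a $1$-Lipschitz function of $\log|f|$. Hence
$$|G_{I_+}(u_N)-G_{I_-}(u_N)|\le\min\big(1,|\langle\log u_N\rangle_{I_+}-\langle\log u_N\rangle_{I_-}|\big)\le2\sqrt{q_I^f}.$$
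Geometric means are multiplicative, and $G_{I_\pm}(h)\le\sup_{Q_I}|h|$. So (3.6) and (4.4) give
$$\mathcal E_J(\phi_N)\lesssim\mathcal E_J(h)+\sum_{I\subset J}|I|^sq_I^f\sup_{Q_I}|h|^2\lesssim|J|^s(x_J+x_J^2).$$
Also $G_J(\phi_N)\to G_J(h)\ge e^{-Cx_J}$. By (4.2) and (4.6), $X^0(q)_J\lesssim x_J$, uniformly in $J$. Lemma 2.1(a) now gives $X^0(q)\le X^0(q^f)$. ∎

**Proof of Theorem B.** Since $q^f\lesssim p^f$, we have $\xi^f\le X^0(p^f)$. Proposition 6.3 gives the reverse inequality. By Lemma 6.1(c) and Proposition 6.2,
$$[f]=\overline{\mathcal N(p^f)}=\mathcal M(\xi^f).$$
Thus $\xi^g\ge\xi^f$ implies $[g]\subset[f]$. Conversely, if $g\in\mathcal M(\xi^f)$, then Proposition 6.3 and Lemma 2.1(b) give $\xi^f\le\xi^g$.

Taking $g=1$, we see that $f$ is cyclic if and only if $\xi^f=0$. By (2.2), this is equivalent to $\xi^f_{\mathbb T}=0$. ∎

It remains to show that every boundary divisor comes from an outer function.

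**Proposition 6.4.** *Let $0\le q\le1$ with $x=X(q)$ finite, and let $h=h_x$. Then $\xi^h=X^0(q)$.*

*Proof.* By (4.5) and Proposition 6.3, $X^0(q)\le\xi^h$. By Lemma 2.1(a), it suffices to prove that $\xi^h_J\lesssim x_J$, uniformly in $J$.

Fix $J$ and write $h=uv$ with $u=h_{x,J}$. The function $v$ is outer, and
$$q^h\le2q^u+2q^v,\qquad q^v\le2q^h+2q^u .$$
So $X(q^v)$ is finite and $\xi^h\le\xi^u+\xi^v$. Apply (4.2) to $\phi=u$ and $q^u$. With (3.6), Proposition 4.3 and (4.6), this gives $\xi_J^u\lesssim x_J$.

We finish by showing that $\xi_J^v=0$. We may assume $J\ne\mathbb T$, since otherwise $v=1$.

First let $L\subset J$ have positive distance from $\mathbb T\setminus J$. The series defining $v$ involves only arcs disjoint from $J$ and the finitely many ancestors of $J$. By (2.4), $\log|v|$ is therefore Lipschitz on $L$. So $q^v_I=O(|I|^2)$ for $I\subset L$, and $\sum_{I\subset L}|I|^sq_I^v<\infty$. Inequality (4.2) with $\phi=1$ gives $\xi^v_L=0$.

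Now let $I_1\supset I_2\supset\cdots$ be the proper dyadic subarcs of $J$ adjacent to one of its endpoints, and put $t_k=\xi^v_{I_k}$. By the previous paragraph, $t_k=F(t_{k+1})/2$. In particular, $t_{k+1}\le2t_k$.

Define $\eta_{I_k}=t_{k+1}$, and $\eta=0$ on all other arcs. Then $\eta\le\Phi\eta$ and $\eta\le2X(q^v)$. Lemma 2.1(a) gives $\eta\le\xi^v$, that is, $t_{k+1}\le F(t_{k+1})/2$. Since $F(t)<2t$ for $t>0$, all the $t_k$ vanish. Thus $\xi^v$ vanishes on both halves of $J$, and $\xi_J^v=0$. ∎

**Proof of Theorem C.** The first assertion was proved in Section 5.

Let $(\Theta,\xi)$ be a pair as in the theorem, and put $q=\max(q^\Theta,\hat\xi^2)$. By Lemma 2.1(b) and subadditivity, $\xi\le X^0(q)\le2\xi$. Applying $\Phi^k$ and letting $k\to\infty$ gives $X^0(q)=\xi$. By (4.5), Lemma 5.1 and Proposition 6.4, the outer function $h=h_{X(q)}\in\mathcal D_s$ satisfies
$$\Theta h\in\Theta H^2\cap\mathcal M(\xi),\qquad\xi^h=\xi.\tag{6.2}$$
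In particular, $\Theta H^2\cap\mathcal M(\xi)$ is a nonzero invariant subspace.

Suppose that the subspace of $(\Theta_1,\xi_1)$ lies in that of $(\Theta_2,\xi_2)$. Take $h$ as in (6.2) for the first pair. From $\Theta_1h\in\Theta_2H^2$ we see that $\Theta_2$ divides $\Theta_1$. From $\Theta_1h\in\mathcal M(\xi_2)$ we get $h\in\mathcal M(\xi_2)$, because membership depends only on the boundary modulus. Proposition 6.3 and Lemma 2.1(b) then give $\xi_2\le\xi^h=\xi_1$. The converse implication is immediate. This proves the inclusion criterion, and hence injectivity.

Finally, by Theorems RS and B, every nonzero invariant subspace has the form $\Theta H^2\cap\mathcal M(\xi^f)$, with $f$ outer and $f,\Theta f\in\mathcal D_s$. Lemma 5.1 gives $f\in\mathcal N(q^\Theta)$. So $X^0(q^\Theta)\le\xi^f$ by Proposition 6.3. This proves surjectivity. ∎

## 7. Boundary uniqueness sets

The dyadic capacity (1.1), with $J=\mathbb T$, has the same Borel null sets as the classical capacity [3, 6]. We use three standard facts from potential theory on trees [3, 7]:

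- If $\sum|I|^sa_I^2<\infty$, then $\sum_{I\ni\zeta}|a_I|<\infty$ q.e.
- The infimum in (1.1) is unchanged if the constraint is imposed only q.e.
- With this relaxation, the infimum is attained.

**Proof of Theorem D.** By (4.5), it suffices to show that
$$\{g\in\mathcal D_s:\ g=0\text{ q.e. on }E\}=\mathcal N(\kappa^2).$$

Clearly $\kappa_J\le1$. Put $u_J=2^{-s}(\kappa_{J_+}+\kappa_{J_-})\le2$. Optimizing first over $t=a_J$ in (1.1) gives the usual recursion
$$\kappa_J=\min_{0\le t\le1}\big(t^2+(1-t)^2u_J\big)=\frac{u_J}{1+u_J}\le\frac23,$$
with the minimum attained only at $t=\kappa_J$. Iterating, we see that the minimizer for $\mathbb T$ satisfies $\sum_{I\ni\zeta}a_I=1-\prod_{I\ni\zeta}(1-\kappa_I)$. Hence $\sum_{I\ni\zeta}\kappa_I=\infty$ q.e. on $E$.

If $g\in\mathcal N(\kappa^2)$, then $\sum_{I\ni\zeta}\kappa_I|g(z_I)|<\infty$ q.e. The points $z_I$ with $I\ni\zeta$ approach $\zeta$ nontangentially. So $g=0$ q.e. on $E$.

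Conversely, suppose that $g\neq0$ vanishes q.e. on $E$. Let $e_J=|g(z_{J'})|$, where $J'$ is the parent of $J$, and let $e_{\mathbb T}=0$. Put $d_J=|g(z_J)|-e_J$. By Harnack's inequality, $|d_J|\lesssim\omega_J$ for $J\ne\mathbb T$. So $S=\sum|J|^sd_J^2<\infty$.

If $e_J>0$, the family $a_I=|d_I|/e_J$ satisfies the constraint in (1.1) q.e. Thus, for every $J$,
$$|J|^s\kappa_Je_J^2\le\sum_{I\subset J}|I|^sd_I^2.\tag{7.1}$$
Since $e_{J_\pm}=e_J+d_J$, expanding the squares gives
$$\kappa_Je_J^2+(1+u_J)(d_J+\kappa_Je_J)^2=d_J^2+2^{-s}\sum_\pm\kappa_{J_\pm}e_{J_\pm}^2 .$$
Multiply by $|J|^s$ and sum over $|J|\ge2^{-N}$. After telescoping, the term left at generation $N+1$ is at most $S$, by (7.1). Hence $\sum|J|^s(d_J+\kappa_Je_J)^2\le2S$. Since $\kappa_J|g(z_J)|\le|d_J+\kappa_Je_J|+|d_J|$, we conclude that $g\in\mathcal N(\kappa^2)$. ∎

## 8. Proof of Corollary E

We build a tree $\mathcal T$ of dyadic arcs in stages, starting from $\mathbb T$. Stage $j$ begins with $k_j$ generations in which only the half $J_-$ of each current arc is kept. These are followed by $\ell_j=j2^{k_j}$ generations in which both halves are kept. We take $k_j=jN_j$, where $N_j=2^{\ell_1+\dots+\ell_{j-1}}$ is the number of arcs at the start of stage $j$. Let $E$ be the intersection, over all generations, of the unions of the closures of the kept arcs.

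The set $E$ is covered by $N_j$ arcs of length at most $2^{-k_j}$, and $N_j/k_j\to0$. So $E$ has logarithmic capacity zero.

The arcs of stage $j$ have total length at most $2^{-(k_1+\dots+k_{j-1})}(1+j)$. Hence $\sum_{J\in\mathcal T}|J|<\infty$, which implies that $\log\operatorname{dist}(\cdot,E)\in L^1(\mathbb T)$. By Taylor and Williams [26, Theorem 3.3], there is an outer $f\in C^\infty(\overline{\mathbb D})$ with zero set exactly $E$.

Fix $s\in[0,1)$. We have $|f(z_J)|=O(|J|)$ for $J\in\mathcal T$, so $f\in\mathcal N(1_{\mathcal T})$. By Proposition 6.3 and Theorem B, it suffices to show that $X^0(1_{\mathcal T})\ne0$.

Let $x=X(\varepsilon1_{\mathcal T})$, and let $\mu_j\ge\varepsilon$ be the minimum of $x$ over the kept arcs in the last generation of stage $j$. Going up one generation in which both halves are kept multiplies the minimum of $e^x-1$ by at least $\lambda$. Going up any generation multiplies the minimum of $x$ by at least $1/2$. Therefore, for $j\ge2$,
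$$\mu_{j-1}\ge2^{-k_j}\big(\ell_j\log\lambda+\log\mu_j\big)=j\log\lambda+2^{-k_j}\log\mu_j .$$
Since $\mu_j\ge\varepsilon$, we get $\mu_{j-1}\ge1$ for all large $j$. Downward induction then gives $\mu_{j-1}\ge1$ for every $j\ge2$ with $j\log\lambda\ge1$. This range of $j$ does not depend on $\varepsilon$, so $X^0(1_{\mathcal T})\ne0$. ∎
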